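\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Whittaker vectors and instanton counting]{Whittaker vectors, topological recursion and instanton counting for every simple group}
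\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple complex Lie group. We show that at every non-critical level the Gaiotto vector attached to $G$ is the partition function of an Airy structure, and that its norm is the Nekrasov instanton partition function of pure $\mathcal N=2$ gauge theory with group $G$. The first statement extends theorems of Borot, Bouchard, Chidambaram and Creutzig to all types and levels, and settles their two conjectures in types B and C. The second was known for simply-laced groups and was conjectured for the others by Keller, Mekareeya, Song and Tachikawa. We prove it by showing that both sides obey the same recursion of Zamolodchikov type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $G$ be a simple, simply connected complex group with dual Coxeter number $h^\vee$. The instanton partition function of pure $\mathcal N=2$ gauge theory \cite{Nek} is the series
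\[
\mathfrak Z=\sum_{d\ge0}\Lambda^{2h^\vee d}Z_d(Q,\eps_1,\eps_2),\qquad Z_d=\int_{\cU^d}1,
\]
where $\cU^d$ is the Uhlenbeck space of framed $G$-bundles of instanton number $d$ and the integral is equivariant. Following \cite{AGT,Gai}, Keller, Mekareeya, Song and Tachikawa \cite{KMST} conjectured that $\mathfrak Z$ is the norm of a Whittaker vector, the Gaiotto vector, in a module over a simply-laced $\cW$-algebra. When $G$ is not simply laced, the module is twisted by a diagram automorphism. They checked the one-instanton term in a number of cases. The conjecture was proved in type A by Schiffmann and Vasserot \cite{SV} and by Maulik and Okounkov \cite{MO}, and in types ADE by Braverman, Finkelberg and Nakajima \cite{BFN}. To our knowledge the other types have remained open. Braverman's theorem \cite{Bra} covers all $G$, but concerns a different partition function, which counts bundles with a parabolic structure.

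Borot, Bouchard, Chidambaram and Creutzig \cite{BBCC} discovered that Gaiotto vectors can be partition functions of Airy structures, and can therefore be computed by topological recursion. They proved this in type A at every level and in type D at the self-dual level. In types B and C their result is at the self-dual level and depends on two conjectures. They did not treat the exceptional types. Later, Borot, Chidambaram and Umer \cite{BCU} continued the self-dual type A recursion analytically in $\Lambda$.

The statement one would like is that topological recursion computes $\mathfrak Z$ for every $G$ and every level, unconditionally. This requires both the missing Airy structures and the conjecture of \cite{KMST}. We supply both.

\subsection{Main results and outline}

Section 2 fixes the setting and lists the results that we quote.

In Section 3 we prove our first main result, Theorem \ref{thm:airy}. For every $G$ and every non-critical level, the Whittaker constraints form an Airy structure exactly when $Q$ is regular. No formula for the generators of the $\cW$-algebra is needed. Along the way we prove \cite[Conjectures 6.1 and 7.2]{BBCC}.

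In Section 4 we determine the poles of $Z_d$ for every $G$ (Theorem \ref{thm:geo}). They are simple and lie on the hyperplanes $\gamma(Q)+m\eps_1+n\eps_2=0$, where $\gamma$ is a root. Each residue is an explicit multiple of a lower $Z_{d'}$ at a shifted point. Recursions of this shape go back to Zamolodchikov \cite{Zam}. For instanton sums they are due to Poghossian \cite{Pog} for $SU(2)$ and to Sysoeva and Bykov \cite{SB} for $SU(N)$, and our formula is the root-theoretic form of theirs. We derive it from a local product decomposition of the moduli space. The mechanism is the one behind Givental's recursion for $J$-functions \cite{Giv}.

In Section 5 we compute the Kac determinant of the twisted Verma modules, and show that the norm of the Gaiotto vector obeys the same recursion up to unknown polynomial factors.

In Section 6 we show that these factors equal $1$. This gives our second main result, Theorem \ref{thm:main}: for every simple $G$, the suitably normalised Gaiotto vector $|w\rangle$ satisfies
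\[
\langle w|w\rangle=\mathfrak Z .
\]
Comparing residues is how this identity was proved for $SU(2)$ in \cite{FL,HJS}. Our argument also gives a new proof of it in types ADE. Corollary \ref{cor:main} combines the two theorems.

Two things are not done here. The parameter $\Lambda$ stays formal. Also, for non-simply-laced $G$ we identify the norm, but we do not construct an action of the $\cW$-algebra on intersection cohomology as \cite{BFN} does in types ADE.

\subsection{Notational conventions}

We write $\g$, $T_G$, $\h$, $\Phi$ and $\mathfrak W$ for the Lie algebra, maximal torus, Cartan subalgebra, root system and Weyl group of $G$. The lacing number is $r\in\{1,2,3\}$. We put $r_\gamma=1$ for a long root and $r_\gamma=r$ for a short root; in types ADE all roots are long. We set
\[
\hbar=-\eps_1\eps_2,\qquad \kappa=-\eps_2/\eps_1,\qquad \eps=\eps_1+\eps_2 .
\]
To $\gamma\in\Phi$ and integers $m,n\ge1$ we attach the \emph{Kac hyperplane} $H=H_{\gamma,m,n}=\{l_H=0\}$, together with the data
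\[
l_H=\gamma(Q)+m\eps_1+n\eps_2,\qquad d_H=r_\gamma mn,\qquad Q'=Q+m\eps_1\gamma^\vee .
\]
If $f$ has at most a simple pole on $H$, then $\Res_Hf=(l_Hf)|_H$. The symbol $\deg$ applied to a rational function means its degree in $Q$.

\section{Preliminaries}

\subsection{Instanton moduli spaces}

Let $\Sigma=\mathbb P^1_z\times\mathbb P^1_t$ and $D_\infty=\{z=\infty\}\cup\{t=\infty\}$. Let $\Bun^d$ be the moduli space of $G$-bundles on $\Sigma$ of instanton number $d$, trivialised along $D_\infty$. It coincides with the space of framed bundles on $\mathbb P^2$. The torus $\mathbb T=T_G\times(\C^*)^2$ acts on it, and $(Q,\eps_1,\eps_2)$ denotes a point of $\operatorname{Lie}\mathbb T$. We use three facts from \cite[Parts I and II]{BFG}.

\begin{itemize}
\item[(U1)] $\Bun^d$ is smooth of dimension $2h^\vee d$. It is open and dense in the affine $\mathbb T$-variety $\cU^d=\bigsqcup_{d'\le d}\Bun^{d'}\times S^{d-d'}\mathbb A^2$.
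\item[(U2)] There is a $G$-invariant map $\cU^d\to S^d\mathbb A^1$ extending the projection of $S^d\mathbb A^2$. After base change to the space of $d$ distinct ordered points of $\mathbb A^1$, the spaces $\cU^d$ and $(\cU^1)^d$ are $G$-equivariantly isomorphic.
\item[(U3)] Let $V$ be the basic representation of the affine algebra of $\g$, with vacuum vector $v$ and completion $\widehat V$. The thick affine Grassmannian classifies $G$-bundles on $\mathbb P^1_t$ trivialised on the formal neighbourhood of $\infty$. It is a closed subscheme of $\mathbb P(\widehat V)$, and its open subset where the $v$-coordinate is invertible is a free orbit of $\exp(t^{-1}\g[\![t^{-1}]\!])$. The scheme $\Bun^d$ is the scheme of degree $d$ maps from $\mathbb P^1_z$ to this Grassmannian that send $\infty$ to $[v]$.
\end{itemize}

Let $Y$ be an affine $\mathbb T$-scheme of finite type that is contracted to a point by a one-parameter subgroup. Its equivariant volume $e(Y)=\int_Y1$ is the leading term, of degree $-\dim Y$, of the character $\ch\C[Y]$ expanded at the identity of $\mathbb T$. For a vector space with weights $\chi_j$ it is $1/\prod\chi_j$. It depends only on the top-dimensional cycle of $Y$ and is preserved by finite birational maps \cite[\S4]{Bri}. By definition $Z_d=e(\cU^d)$. This function is $\mathfrak W$-invariant.

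\subsection{$\cW$-algebras and twisted modules}

Attach to $G$ the simply-laced Lie algebra $\tilde\g$ of the table below, with its diagram automorphism $\sigma$ of order $r$. Let $\tilde\h$ be its Cartan subalgebra, identified with its dual by the form for which roots have square $2$. Then $\h=\tilde\h^\sigma$, and the roots of $G$ are the sums over the $\sigma$-orbits of roots of $\tilde\g$. The orbit giving $\gamma$ consists of $r/r_\gamma$ mutually orthogonal roots. An element of $\h$ is regular for $G$ if and only if it is regular for $\tilde\g$.

Choose basic Weyl-invariant polynomials $P_i$ on $\tilde\h$, of degrees $\Delta_i$, that are eigenvectors of $\sigma$ and are permuted by complex conjugation.
\[
\begin{array}{c|c|c|c|c|c}
G&\tilde\g&r&h^\vee&\Delta_i\ \text{ with }\sigma P_i=P_i&\text{other }\Delta_i\\ \hline
ADE&\g&1&\max\Delta_i&\text{all}&\text{none}\\
B_n&A_{2n-1}&2&2n-1&2,4,\dots,2n&3,5,\dots,2n-1\\
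C_n&D_{n+1}&2&n+1&2,4,\dots,2n&n+1\\
F_4&E_6&2&9&2,6,8,12&5,9\\
G_2&D_4&3&4&2,6&4,4
\end{array}
\]
For $m\in\frac1r\Z$ let $\tilde\h_m$ be the $e^{2\pi\mathrm im}$-eigenspace of $\sigma$. Call $(i,m)$ a \emph{label} if $\sigma P_i=e^{2\pi\mathrm im}P_i$. In that case $\nabla P_i(Q)\in\tilde\h_m$ for $Q\in\h$. The gradients $\nabla P_i(Q)$ form a basis of $\tilde\h$ if and only if $Q$ is regular.

We read two facts off the table. First, every label with $m\ne0$ satisfies
\begin{equation}\label{eq:slope}
\Delta_i\le h^\vee r|m|,
\end{equation}
and equality holds for exactly two labels, $(i_+,\frac1r)$ and $(i_-,-\frac1r)$. Second, for fixed $m$,
\begin{equation}\label{eq:count}
\sum_{i\,:\,(i,m)\text{ a label}}(\Delta_i-1)=\#\{\gamma\in\Phi_+ : rm\in r_\gamma\Z\}.
\end{equation}

Let $\mathcal H$ be the Heisenberg vertex algebra of $\tilde\h$, with $[\J_m(x),\J_n(y)]=\hbar m(x,y)\delta_{m+n,0}$. Let $\cW$ be the principal $\cW$-algebra of $\tilde\g$ at shifted level $\kappa\in\C^*$. We use its Miura realisation; see \cite[Chapter 15]{FBZ} and \cite[Appendix B]{BFN}.

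\begin{itemize}
\item[(W1)] $\cW$ is a $\sigma$-stable subalgebra of $\mathcal H$, strongly and freely generated by fields $\W^i$ of conformal weight $\Delta_i$. The field $\W^i$ is $P_i(\J)$ plus a sum over $k\ge1$ of products of $\Delta_i-k$ derivatives of currents, with coefficients that are homogeneous polynomials of degree $k$ in $\eps_1,\eps_2$.
\item[(W2)] For generic $\kappa$ and each simple root $\alpha$ of $\tilde\g$, we have $\cW\subset\mathrm{Vir}_\alpha\otimes\mathcal H(\alpha^\perp)$. Here $\mathrm{Vir}_\alpha$ is generated by the Virasoro field $\hbar^{-1}\big(\frac14{:}\J(\alpha)^2{:}+\frac\eps2\partial\J(\alpha)\big)$.
\end{itemize}
By averaging over $\sigma$, we take $\W^i$ to be an eigenvector with the same eigenvalue as $P_i$.

For $Q\in\h$, let $\cF_Q$ be the $\sigma$-twisted Fock module. It is generated from $|Q\rangle$ by the modes $\J_m(x)$ with $x\in\tilde\h_m$. The zero modes act by $\J_0(x)=(x,Q+\eps\rho)$, where $\rho$ is the Weyl vector of $\tilde\g$. We grade $\cF_Q$ by \emph{energy}, a mode of index $-m$ raising the energy by $rm$. Let $\p(d)$ be the dimension of the part of energy $d$, with $\p(d)=0$ for $d<0$. The graded dual is a right module generated by $\langle Q|$.

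The twisted fields are $\W^i(z)=\sum\W^i_mz^{-m-\Delta_i}$, summed over labels. We put $\W_\pm=\W^{i_\pm}_{\pm1/r}$. By (W1) and Wick's theorem, $\W^i_m$ is homogeneous of degree $\Delta_i$ in $Q$, $\eps_1$, $\eps_2$ and the non-zero modes of $\J$. For $m\neq0$ each term contains a non-zero mode, so
\begin{equation}\label{eq:lead}
\W^i_m=\J_m\big(\nabla P_i(Q)\big)+(\text{terms of degree at most }\Delta_i-2\text{ in }Q).
\end{equation}

\begin{defin}[\cite{KMST}]
The \emph{Gaiotto vector} is a series $|w\rangle=\sum_d\Lambda^{h^\vee d}|w_d\rangle$, with $|w_d\rangle\in\cF_Q$ of energy $d$ and $|w_0\rangle=|Q\rangle$, such that $\W_+|w\rangle=\Lambda^{h^\vee}|w\rangle$ and all other positive modes kill $|w\rangle$. The covector $\langle w|$ is defined in the same way by the right action of $\W_-$ and of the other negative modes. The \emph{norm} of the Gaiotto vector is $\langle w|w\rangle$.
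\end{defin}

\subsection{Airy structures}

Give degree $1$ to the variables $x_a$, to $\hbar\partial_{x_a}$ and to $\hbar^{1/2}$. A family of operators $\mathsf H_a=\hbar\partial_{x_a}+\mathsf P_a$ is an \emph{Airy structure in normal form} if each $\mathsf P_a$ has only terms of degree at least $2$, and each commutator $[\mathsf H_a,\mathsf H_b]$ lies in $\hbar$ times the left ideal generated by the family. An Airy structure is an invertible linear transform of such a family. The equations $\mathsf H_a\cZ=0$ then have a unique solution of the form
\[
\cZ=\exp\sum_{\substack{g\in\frac12\Z_{\ge0},\ n\ge1\\2g-2+n>0}}\hbar^{g-1}F_{g,n},
\]
with $F_{g,n}$ homogeneous of degree $n$ in $x$ \cite{KS,BBCCN}. It is called the \emph{partition function}. The equations compute $F_{g,n}$ by induction on $2g-2+n$, and this is the topological recursion. In our examples the energy grading makes all sums finite.

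\section{Airy structures for Gaiotto vectors of all types}

\subsection{Ordering the modes}

A monomial $\W^{i_1}_{m_1}\cdots\W^{i_s}_{m_s}$ has \emph{weight} $\sum\Delta_{i_j}$ and \emph{index} $\sum m_j$. Fix a total order on the modes that refines the order by index, in which $\W_+$ is the least positive mode and $\W_-$ is the greatest negative mode. A monomial is \emph{ordered} if its factors increase weakly from left to right.

For fixed index and bounded weight, only finitely many ordered monomials end below a given mode. Hence any series of such monomials converges in the completed algebra of twisted modes.

\begin{lem}\label{lem:order}
A monomial of weight $q$ equals the ordered monomial with the same factors, plus a series of ordered monomials of the same index and of weight at most $q-2$.
\end{lem}

\begin{proof}
Let $\cW_{\le q}$ consist of the elements of $\cW$ that involve products of at most $q$ currents. The expressions $\partial^kP_i(\J)$ are algebraically independent. So $\cW_{\le q}$ is spanned by the normally ordered products of derivatives of generators with $\sum\Delta_i\le q$. For $x\in\cW_{\le q}$, $y\in\cW_{\le q'}$ and $j\ge0$, Wick's theorem gives $x_{(j)}y\in\cW_{\le q+q'-2}$.

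Let $\mathcal A_q$ be the closed span of the monomials of weight at most $q$. The twisted Borcherds identity gives
\begin{equation}\label{eq:bor}
(x_{(-1)}y)_{(\mu+\nu)}=\sum_{j\ge0}\big(x_{(\mu-1-j)}y_{(\nu+j)}+y_{(\nu-1-j)}x_{(\mu+j)}\big)-\sum_{j\ge1}\binom\mu j(x_{(j-1)}y)_{(\mu+\nu-j)} .
\end{equation}
By induction on $q$, the modes of $\cW_{\le q}$ therefore lie in $\mathcal A_q$. The formula $[x_{(\mu)},y_{(\nu)}]=\sum_{j\ge0}\binom\mu j(x_{(j)}y)_{(\mu+\nu-j)}$ then shows that $[\W^i_m,\W^j_n]\in\mathcal A_{\Delta_i+\Delta_j-2}$. Thus a monomial of weight $q$ can be reordered modulo $\mathcal A_{q-2}$, and a second induction on $q$ finishes the proof.
\end{proof}

For the rest of this subsection and in the next, we fix $\kappa\in\C^*$ and set $\eps_1=\hbar^{1/2}\kappa^{-1/2}$ and $\eps_2=-\hbar^{1/2}\kappa^{1/2}$.

\begin{prop}\label{prop:extra}
The commutator of two positive modes is $\hbar$ times a series of monomials, with coefficients in $\C[\hbar^{1/2}]$, each of which ends in a positive mode other than $\W_+$.
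\end{prop}

\begin{proof}
By Lemma \ref{lem:order}, $[\W^i_m,\W^j_n]$ is a series of ordered monomials of index $m+n>0$ and weight $q\le\Delta_i+\Delta_j-2$. By homogeneity, the coefficient of such a monomial is a multiple of $\hbar^{(\Delta_i+\Delta_j-q)/2}$. Its last factor is a positive mode.

Suppose this factor is $\W_+$. Then all its positive factors equal $\W_+$, and there are at least $r(m+n)$ of them. By \eqref{eq:slope}, $q\ge h^\vee r(m+n)\ge\Delta_i+\Delta_j$, which is a contradiction.
\end{proof}

\begin{rem}
In the language of \cite{BBCC}, the mode $\W_+$ is extraneous. The proof uses only \eqref{eq:slope} and the fact that the generators are $\sigma$-eigenvectors with algebraically independent leading terms. It therefore applies to the generators chosen in \cite[\S\S6--7]{BBCC}, including those of $\cW(\mathfrak{gl}_{2n})$, where the additional field of weight $1$ satisfies \eqref{eq:slope} strictly. This proves Conjectures 6.1 and 7.2 of that paper.
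\end{rem}

\subsection{The Airy structure}

We realise $\cF_Q$ as a polynomial ring. Negative modes of $\J$ act by multiplication by linear forms, and positive modes act as $\hbar$ times constant vector fields.

\begin{thm}\label{thm:airy}
Let $G$ be any simple group, and let $\kappa\in\C^*$, $Q\in\h$ and $T\in\C$. The operators
\[
\W^i_m-\hbar^{h^\vee/2}\,T\,\delta_{i,i_+}\delta_{m,1/r}\qquad(m>0)
\]
form an Airy structure if and only if $Q$ is regular. The same holds for the right action of the negative modes, with $\W_-$ shifted.
\end{thm}

\begin{proof}
By \eqref{eq:lead} and homogeneity, $\W^i_m$ has no term of degree $0$, and its term of degree $1$ is $\J_m(\nabla P_i(Q))$. The shift has degree $h^\vee\ge2$. The terms of degree $1$ form a basis of the positive modes of $\J$ exactly when the gradients form a basis of $\tilde\h$, that is, when $Q$ is regular.

In that case we choose coordinates with $\J_m(\nabla P_i(Q))=\hbar\,\partial/\partial x^i_m$, and the family is in normal form. The shift does not change commutators. By Proposition \ref{prop:extra}, these lie in $\hbar$ times the left ideal generated by the unshifted members of the family. The argument for the right action is the mirror image.
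\end{proof}

Write $\W^i_m=\hbar\,\partial/\partial x^i_m+\mathsf P^i_m$ in these coordinates. The topological recursion is then
\begin{equation}\label{eq:TR}
\frac{\partial F_{g,n+1}}{\partial x^i_m}=T\,\delta_{i,i_+}\delta_{m,1/r}\,\delta_{g,h^\vee/2}\,\delta_{n,0}-\big[\cZ^{-1}\mathsf P^i_m\cZ\big]_{g,n},
\end{equation}
where $[\,\cdot\,]_{g,n}$ extracts the coefficient of $\hbar^g$ in degree $n$ in $x$.

\subsection{The norm}

Let $\W_I$ run over the ordered monomials in positive modes of index $d/r$, and $\W_J$ over those in negative modes of index $-d/r$. There are $\p(d)$ of each. Define the Gram matrix
\[
K_d=\big(\langle Q|\W_I\W_J|Q\rangle\big)_{I,J}.
\]
Its entries are polynomials in $Q,\eps_1,\eps_2$. Let $N_d$ be the entry of $K_d^{-1}$ indexed by $\W_-^d$ and $\W_+^d$. Let $(\xi^i)$ be the basis dual to $(\nabla P_i(Q))$, and put $f(Q)=r\,(\xi^{i_+},\xi^{i_-})$.

\begin{lem}\label{lem:top}
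Let $\eps_1\eps_2\ne0$. Then $\deg\det K_d=\sum_H\p(d-d_H)$, the sum being over all triples $(\gamma,m,n)$, and the top-degree part of $\det K_d$ is non-zero at every regular $Q$. The function $f$ is non-zero and homogeneous of degree $2-2h^\vee$, and
\[
N_d=\frac1{d!}\Big(\frac{f(Q)}\hbar\Big)^d+(\text{lower degree in }Q).
\]
\end{lem}

\begin{proof}
Let $\delta(I)$ be the sum of $\Delta_i-1$ over the factors of $\W_I$. By \eqref{eq:lead}, the $(I,J)$ entry has degree at most $\delta(I)+\delta(J)$. Its part of that degree is the Gram matrix of the corresponding monomials in the $\J_m(\nabla P_i(Q))$, and this matrix is invertible for regular $Q$.

The number of monomials $\W_I$ that contain $\W^i_m$ at least $k$ times is $\p(d-krm)$. By \eqref{eq:count}, it follows that
\[
\sum_I\delta(I)=\sum_{\gamma\in\Phi_+}\sum_{j,k\ge1}\p(d-r_\gamma jk).
\]
The same holds for $J$, which gives the degree of the determinant.

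For the leading Gram matrix, the basis vector dual to $\W_+^d$ is $\frac1{d!}\big(\frac r\hbar\J_{-1/r}(\xi^{i_+})\big)^d|Q\rangle$, and there is a similar formula for the covector dual to $\W_-^d$. Their pairing is $(f/\hbar)^d/d!$. Finally, for real regular $Q$ the vectors $\xi^{i_+}$ and $\xi^{i_-}$ are complex conjugate, so $f(Q)>0$.
\end{proof}

By homogeneity, $K_d$ is also invertible over $\C(\!(\hbar^{1/2})\!)$ when $\kappa$ and a regular $Q$ are fixed. The Whittaker equations force $\langle Q|\W_I|w_d\rangle$ to be $1$ for $\W_I=\W_+^d$ and $0$ otherwise, and these conditions determine $|w_d\rangle$. Theorem \ref{thm:airy} provides a solution. We conclude:

\begin{cor}\label{cor:norm}
The Gaiotto vector and covector exist and are unique. Their expansions in $\hbar^{1/2}$ are the partition functions of the two Airy structures of Theorem \ref{thm:airy}, with $\hbar^{h^\vee/2}T=\Lambda^{h^\vee}$. Moreover $\langle w|w\rangle=\sum_d\Lambda^{2h^\vee d}N_d$.
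\end{cor}

\section{Poles of the instanton partition function}

Fix a Kac hyperplane $H=H_{\gamma,m,n}\subset\operatorname{Lie}\mathbb T$, and consider the formal sum of linear forms on $H$
\[
\Theta_H=\sum_{\alpha\in\Phi}\ \sum_{i,j\ge1}\Big([\alpha(Q)+i\eps_1+j\eps_2]-[\alpha(Q')+i\eps_1+j\eps_2]\Big).
\]
Each form occurs only finitely often in it.

\begin{thm}\label{thm:geo}
After cancellation, $\Theta_H$ is a sum of $2h^\vee d_H$ forms, exactly one of which is zero. Let $D_H$ be the product of the others. The only poles of $Z_d$ that depend on $Q$ lie on the Kac hyperplanes with $d_H\le d$. They are at most simple, and
\[
\Res_HZ_d=\frac{Z_{d-d_H}(Q',\eps_1,\eps_2)}{D_H}.
\]
\end{thm}

The forms in $\Theta_H$ that do not depend on $Q$ come from $\alpha=\pm\gamma$. They are the $i\eps_1+j\eps_2$ with $-m<i\le m$ and $-n<j\le n$. Hence
\begin{equation}\label{eq:degD}
\deg D_H=2h^\vee d_H-4mn .
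\end{equation}

\subsection{An affine model}

Let $g=\exp\sum_{i,j\ge1}\xi_{ij}z^{-i}t^{-j}$ with $\xi_{ij}\in\g$. Taking $t$ as the loop variable, $g$ sends $v$ to a vector $g\cdot_tv\in\widehat V[\![z^{-1}]\!]$. Taking $z$ as the loop variable, we get $g^{-1}\cdot_zv\in\widehat V[\![t^{-1}]\!]$.

Let $Y^d$ be the scheme of triples $(f_1(z),f_2(t),g)$, with $f_1$ and $f_2$ monic of degree $d$, such that
\begin{equation}\label{eq:Y}
f_1(z)\,g\cdot_tv\ \text{ is polynomial in }z,\qquad f_2(t)\,g^{-1}\cdot_zv\ \text{ is polynomial in }t .
\end{equation}
An element $(\tau,q_1,q_2)\in\mathbb T$ conjugates by $\tau$ and substitutes $(z/q_1,t/q_2)$, keeping $f_1$ and $f_2$ monic. The coordinates on $Y^d$ correspond to the weights
\begin{equation}\label{eq:wts}
i\eps_1,\qquad j\eps_2,\qquad\alpha(Q)+i\eps_1+j\eps_2\qquad(i,j\ge1,\ \alpha\in\Phi\cup\{0\}).
\end{equation}

\begin{lem}\label{lem:Y}
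The scheme $Y^d$ is of finite type and of dimension $2h^\vee d$, and $e(Y^d)=Z_d$.
\end{lem}

\begin{proof}
For $i>d$, the coefficient of $z^{d-i}$ in the part of degree $j$ of $f_1\,g\cdot_tv$ has linear term $(\xi_{ij}t^{-j})v$. The map $\xi\mapsto(\xi t^{-j})v$ is injective, so $\xi_{ij}$ is a decomposable element of $\C[Y^d]$. The same holds for $j>d$. Since $\C[Y^d]$ is positively graded, it is finitely generated.

Take a point of $Y^d$ and divide $f_1\,g\cdot_tv$ by the greatest common divisor of its coordinates. By (U3) we obtain a bundle in $\Bun^{d'}$ for some $d'\le d$. The series $g$ is the transition function between the extensions of the framing to the formal neighbourhoods of the two lines at infinity. Exchanging the lines inverts $g$. So both $g\cdot_tv$ and $g^{-1}\cdot_zv$ have exact denominators of degree $d'$, and \eqref{eq:Y} says that these divide $f_1$ and $f_2$. The points of $Y^d$ are therefore
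\[
\bigsqcup_{d'\le d}\Bun^{d'}\times\mathbb A^{d-d'}\times\mathbb A^{d-d'} .
\]
The locus where $f_1\,g\cdot_tv$ has no zero is open. The same argument in families identifies it with the scheme $\Bun^d$.

The complement of $\Bun^d$ has dimension at most $2h^\vee d-2$, both in $Y^d$ and in $\cU^d$. Hence $\cU^d$ and the closure of $\Bun^d$ in $Y^d$ have the same normalisation, namely $\operatorname{Spec}\Gamma(\Bun^d,\mathcal O)$. So they have the same volume.
\end{proof}

\subsection{Local structure at a fixed instanton}

Let $\mathbb S\subset\mathbb T$ be the subtorus with Lie algebra $H$. Exactly one coordinate on $Y^d$ is $\mathbb S$-invariant, namely the coefficient $c$ of $e_\gamma z^{-m}t^{-n}$ in $\log g$. Put
\[
g_*=\exp(e_\gamma z^{-m}t^{-n}),\qquad y_*=(z^d,t^d,g_*).
\]
By $\mathfrak{sl}_2$-theory, $(e_\gamma t^{-n})^kv\ne0$ if and only if $k\le r_\gamma n$. So $g_*\cdot_tv$ has a pole of order exactly $d_H$ at $z=0$, and symmetrically for $g_*^{-1}\cdot_zv$. In particular, $y_*\in Y^d$ if and only if $d\ge d_H$.

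In the $SL_2$ attached to $\gamma$ we have
\[
g_*=b_1b_2,\qquad b_1=\begin{pmatrix}0&t^{-n}\\-t^n&z^m\end{pmatrix},\qquad b_2=\begin{pmatrix}z^m&0\\t^n&z^{-m}\end{pmatrix}.
\]
An element $s=(\tau,q_1,q_2)\in\mathbb S$ sends $b_1$ to $b_1\gamma^\vee(q_1^m)$ and $b_2$ to $\gamma^\vee(q_1^m)^{-1}b_2$. Therefore $g\mapsto b_1^{-1}gb_2^{-1}$ intertwines the action of $s$ with that of $(\tau\gamma^\vee(q_1^m),q_1,q_2)$. We call the latter the \emph{shifted action}. Its weights are obtained by replacing $Q$ with $Q'$. Since $\gamma(Q')=m\eps_1-n\eps_2$ on $H$, none of the shifted weights \eqref{eq:wts} vanishes on $H$.

Put $\n=z^{-1}t^{-1}\g[z^{-1},t^{-1}]$, so that
\begin{equation}\label{eq:dec}
\g[z^{\pm1},t^{\pm1}]=\g[z,t^{\pm1}]\oplus\n\oplus z^{-1}\g[z^{-1},t].
\end{equation}
Let $\pi:\n\to\n$ be $\operatorname{Ad}_{b_1}^{-1}$ followed by the projection onto $\n$.

\begin{lem}\label{lem:pi}
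The map $\pi$ is surjective. Its kernel $E$ has dimension $2h^\vee d_H$ and $\mathbb S$-character $\Theta_H$, and the zero weight occurs in it once.
\end{lem}

\begin{proof}
Glue the trivial bundles on the open subsets $\{t\ne0\}$, $\{z\neq0\}$ and $\mathbb A^2$ of $\Sigma$ by $g_*$, $b_1$ and $b_2$. The result is a point $\mathcal P$ of $\Bun^{d_H}$. Let $\mathcal E=\operatorname{ad}\mathcal P(-D_\infty)$.

Each of the first two charts is $\mathbb A^1\times\mathbb P^1$. There $\mathcal E$ is a sum of copies of $\mathcal O(-1)$, so it has no cohomology. By Mayer--Vietoris, $H^1(\Sigma\setminus0,\mathcal E)=\n$. The local cohomology $H^2_0(\mathcal E)=H^1(\mathbb A^2\setminus0,\mathcal E)$ is also $\n$, by \eqref{eq:dec}, and the restriction map between the two is $\pi$. We obtain an exact sequence
\[
0\to H^1(\Sigma,\mathcal E)\to\n\xrightarrow{\ \pi\ }\n\to H^2(\Sigma,\mathcal E).
\]
The last group is dual to $H^0(\Sigma,\mathcal E)=0$. The first is the tangent space to $\Bun^{d_H}$ at $\mathcal P$. Finally, $\pi$ is equivariant when its target carries the shifted action, which gives the character.
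\end{proof}

\begin{prop}\label{prop:local}
For $d\ge d_H$, the formal neighbourhood of $y_*$ in $Y^d$ is $\mathbb S$-equivariantly isomorphic to the formal neighbourhood of the origin in $Y^{d-d_H}\times E$, with the shifted action on the first factor. One can arrange that $c-1$ is the coordinate of weight zero on $E$.
\end{prop}

\begin{proof}
We compare points with values in a local Artinian $\C$-algebra $(R,\m)$. Each $\mathbb S$-weight is carried by finitely many coordinates, and each infinitesimal neighbourhood of $y_*$ has finite length. So almost all $\xi_{ij}$ vanish at an $R$-point supported at $y_*$. Such a point thus has $g=e^\eta g_*$ with $\eta\in\n\otimes\m$.

\emph{Step 1: the transition function.} For any $\eta\in\n\otimes\m$, the element $b_1^{-1}gb_2^{-1}$ is the exponential of $\operatorname{Ad}_{b_1}^{-1}\eta$. Since $\m$ is nilpotent, there is a unique factorisation
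\[
g=b_1k_1\,g_0\,k_2b_2
\]
in which $\log k_1$, $\log g_0$ and $\log k_2$ lie in the three summands of \eqref{eq:dec}, tensored with $\m$.

Choose an $\mathbb S$-equivariant projection $\mathrm{pr}:\n\to E$, and consider $\eta\mapsto(\log g_0,\mathrm{pr}\,\eta)$. Its linear part is $(\pi,\mathrm{pr})$, which is bijective by Lemma \ref{lem:pi}. By induction on the length of $R$, the map is a bijection $\n\otimes\m\to(\n\oplus E)\otimes\m$. It is natural in $R$ and $\mathbb S$-equivariant. This remains true if we replace the weight zero component of $\mathrm{pr}\,\eta$ by $c-1$, since the two have the same linear part.

\emph{Step 2: the equations.} The loop group in $t$ acts projectively on $V$. The element $b_1k_1$ belongs to $G(R[z][t^{\pm1}])$. It therefore acts by an $R[z]$-linear automorphism $\beta$ of $V\otimes R[z]$, defined up to a unit of $R[z]$. The element $k_2b_2$ belongs to $G(R[z^{\pm1}][t])$, so it preserves the line spanned by $v$. Hence
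\[
g\cdot_tv=\lambda\,\beta(g_0\cdot_tv)\qquad\text{for a unit }\lambda\in R[z^{\pm1}].
\]
Modulo $\m$, the left side has a pole of order $d_H$ at $z=0$, while $\beta v$ is regular and non-zero there. So there is a unique normalisation of $\beta$ for which $\lambda\in z^{-d_H}(1+z^{-1}\m[z^{-1}])$.

Multiplication by $\lambda$ is a bijection from $z^d(1+z^{-1}\m[z^{-1}])$ to $z^{d-d_H}(1+z^{-1}\m[z^{-1}])$. For $f_1$ in the first set,
\[
f_1\,g\cdot_tv=\beta\big(\lambda f_1\,g_0\cdot_tv\big).
\]
Thus $(f_1,g)$ satisfies the first condition of \eqref{eq:Y} if and only if $(\lambda f_1,g_0)$ does. When they do, $f_1$ and $\lambda f_1$ are polynomials, being the $v$-coordinates of these two vectors.

Now apply the same argument to $g^{-1}=(k_2b_2)^{-1}g_0^{-1}(b_1k_1)^{-1}$, with $z$ and $t$ exchanged. This gives a unit $\lambda'$ that plays the same role for the second condition. The required isomorphism sends $(f_1,f_2,g)$ to $(\lambda f_1,\lambda'f_2,g_0)\in Y^{d-d_H}(R)$ together with the $E$-component of Step 1.
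\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
The first assertion is Lemma \ref{lem:pi}. Choose coordinates $c,y_1,\dots,y_k$ that generate $\C[Y^d]$, and let $l_H,\chi_1,\dots,\chi_k$ be the corresponding weights. A finite graded free resolution over $\C[c,y]$ gives
\[
\ch\C[Y^d]=\frac{\mathcal K}{(1-e^{-l_H})\prod_j(1-e^{-\chi_j})}
\]
with $\mathcal K$ a Laurent polynomial. No $\chi_j$ vanishes on $H$. By \eqref{eq:wts} and Lemma \ref{lem:Y}, the poles of $Z_d$ that depend on $Q$ are therefore on Kac hyperplanes and at most simple.

The element $c-1$ is not a zero divisor in the graded ring $\C[Y^d]$. So setting $c=1$ in the resolution gives a resolution of $B=\C[Y^d]/(c-1)$ over $\C[y]$. Hence $\mathcal K|_{\mathbb S}$ is the Euler characteristic of the Koszul complex of $y_1,\dots,y_k$ on $B$.

This vanishes if $y_*\notin Y^d$, that is, if $d<d_H$. Otherwise, its quotient by $\prod_j(1-e^{-\chi_j})$ depends only on the completion of $B$ at $y_*$ with its $\mathbb S$-action. Indeed, the quotient is the same for every system of generators of the maximal ideal with non-zero weights. By Proposition \ref{prop:local},
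\[
\Big((1-e^{-l_H})\ch\C[Y^d]\Big)\Big|_{\mathbb S}=\ch\C[Y^{d-d_H}](Q')\prod_{0\ne\chi\in\Theta_H}\frac1{1-e^{-\chi}} .
\]
Comparing the terms of degree $1-2h^\vee d$ gives the residue.
\end{proof}

\subsection{Behaviour at large $Q$}

\begin{lem}\label{lem:large}
There is a rational function $f_G(Q)$, homogeneous of degree $2-2h^\vee$ and independent of $\eps_1,\eps_2$, such that for all $d$
\[
Z_d=\frac1{d!}\Big(\frac{f_G(Q)}{\eps_1\eps_2}\Big)^d+\big(\text{degree less than }(2-2h^\vee)d\text{ in }Q\big).
\]
\end{lem}

\begin{proof}
The fixed locus of $T_G$ in $\cU^d$ is $S^d\mathbb A^2$. By the localisation theorem in equivariant Chow groups \cite[\S2]{Bri}, we can write $[\cU^d]=\sum_Xa_X[X]$, where $X$ runs over $\mathbb T$-stable subvarieties of $S^d\mathbb A^2$. Here $a_X$ is homogeneous of degree $\dim X-2h^\vee d$, and its denominator is a product of characters that are non-trivial on $T_G$.

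The volumes $e(X)$ do not depend on $Q$, and $e(S^d\mathbb A^2)=1/(d!\,\eps_1^d\eps_2^d)$. So the part of $Z_d$ of degree $(2-2h^\vee)d$ is $a_d(Q)/(d!\,\eps_1^d\eps_2^d)$, where $a_d$ is the coefficient of $[S^d\mathbb A^2]$ at $\eps_1=\eps_2=0$, and there is no part of higher degree.

The function $a_d$ is the coefficient of the fixed locus in the $T_G$-equivariant localisation of $[\cU^d]$. It is unchanged by equivariant \'etale base change and is multiplicative in products. By (U2), $a_d=a_1^d$. Take $f_G=a_1$.
\end{proof}

\section{Poles of the norm}

In this section $\eps_1$ and $\eps_2$ are fixed complex numbers whose ratio is generic, and in particular irrational. The Kac hyperplanes are then distinct affine hyperplanes in $\h$.

\subsection{Reduction to the Virasoro algebra}

Let $\mathcal V_x$ be the Fock module of the Virasoro algebra with central charge $1+6\eps^2/(\eps_1\eps_2)$, zero mode $x$ and conformal dimension $(\eps^2-x^2)/(4\eps_1\eps_2)$. We quote one fact from the Feigin--Fuchs structure theory \cite{IK}. Let $m,n\ge1$. The modules $\mathcal V_{\pm(m\eps_1-n\eps_2)}$ are irreducible and isomorphic, and they embed in one of the two modules $\mathcal V_{\pm(m\eps_1+n\eps_2)}$, with a shift of the grading by $mn$.

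\begin{lem}\label{lem:vir}
Vacuum expectation values of monomials in the $\W^i_m$ are $\mathfrak W$-invariant polynomials in $Q$. Each $\mathfrak W$-orbit of Kac hyperplanes contains an $H$ such that, for $Q\in H$, there is an injective $\cW$-homomorphism $\cF_{Q'}\to\cF_Q$ that raises the energy by $d_H$.
\end{lem}

\begin{proof}
Let $\gamma$ be a simple root of $G$, the sum of the $\sigma$-orbit of a simple root $\alpha$ of $\tilde\g$. The orbit has $s=r/r_\gamma$ elements. Put $\beta_k=s\,\J_{k/s}(\alpha)-s\eps\,\delta_{k,0}$, where $\alpha$ is projected to $\tilde\h_{k/s}$. Then $[\beta_k,\beta_l]=2\hbar k\,\delta_{k+l,0}$ and $\beta_0=\gamma(Q)$. The operators
\[
L_k=\frac1\hbar\Big(\frac14\sum_j{:}\beta_j\beta_{k-j}{:}-\frac{k\eps}2\beta_k-\frac{\eps^2}4\delta_{k,0}\Big)
\]
make the Fock space of the $\beta_k$ into $\mathcal V_{\gamma(Q)}$, and $L_{-k}$ raises the energy by $r_\gamma k$. We have $\cF_Q=\mathcal V_{\gamma(Q)}\otimes\cF^\perp$, where $\cF^\perp$ depends only on $Q$ modulo $\C\gamma^\vee$.

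Substituting in (W2), we find that the twisted field generating $\mathrm{Vir}_\alpha$ is
\[
s^{-2}\sum_kL_kz^{-k/s-2}+\mathrm{const}\cdot z^{-2}.
\]
The fields for the other roots of the orbit are its monodromy transforms. These roots are orthogonal, so (W2) places $\cW$ in the tensor product of their Virasoro algebras with the Heisenberg algebra of the orthogonal complement. By \eqref{eq:bor}, each mode of $\cW$ is thus a series in the $L_k$ and operators on $\cF^\perp$, with coefficients independent of $\gamma(Q)$.

It follows that expectation values depend on $\gamma(Q)$ only through $\gamma(Q)^2$, which gives invariance under the simple reflections. It also follows that a Virasoro embedding, tensored with the identity of $\cF^\perp$, is a $\cW$-homomorphism. This gives the embedding for $H_{\gamma,m,n}$ or for $H_{-\gamma,m,n}$. These two hyperplanes are conjugate under $\mathfrak W$, and every root is conjugate to a simple one.
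\end{proof}

\subsection{Verma modules}

By Lemmas \ref{lem:order} and \ref{lem:top}, the vectors $\W_J|Q\rangle$ form a basis of a free $\C[\h]$-module that is stable under all modes. Let $M_Q$ be its fibre at $Q$. In the same way, the covectors $\langle Q|\W_I$ give a right module $M'_Q$. The matrices $K_d$ define an invariant pairing between $M'_Q$ and $M_Q$. By Lemma \ref{lem:vir}, the matrices $K_d$ and the matrices of the modes are $\mathfrak W$-invariant.

A \emph{highest-weight vector of weight $Q'$} is a non-zero vector that is killed by the positive modes and has the same eigenvalues for the $\W^i_0$ as $|Q'\rangle$. Let $u\in M_Q$ be such a vector, of energy $k$. Lemma \ref{lem:order} has three consequences, each with a mirror image for right modules.

\begin{itemize}
\item[(V1)] The map $\phi:M_{Q'}\to M_Q$ sending $\W_J|Q'\rangle$ to $\W_Ju$ is a homomorphism. Indeed, the lemma computes the action of a mode on $\W_Ju$ from the eigenvalues alone.
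\item[(V2)] The map $\phi$ is injective. Indeed, for the filtration by weight, the associated graded space of $M_Q$ is a polynomial ring in the negative modes, and $\phi$ acts on it as multiplication by the symbol of $u$.
\item[(V3)] Let $\ell$ be the functional that extracts the coefficient of $\W_-^d$ in energy $d$. Then $\ell\circ\phi=\ell(u)\,\ell$. Indeed, by \eqref{eq:slope}, $\W_-^d$ is the only basis monomial of energy $d$ and weight at least $h^\vee d$.
\end{itemize}

The next proof follows the classical pattern for Kac determinants \cite{BS}. The case $d=1$ is in \cite{KMST}.

\begin{prop}\label{prop:kac}
Up to a non-zero constant, $\det K_d=\prod_Hl_H^{\,\p(d-d_H)}$. At the generic point of $H$, the module $M_Q$ contains a highest-weight vector of weight $Q'$ and energy $d_H$.
\end{prop}

\begin{proof}
Factor $K_d=B_dA_d$. The columns of $A_d$ are the vectors $\W_J|Q\rangle$ and the rows of $B_d$ are the covectors $\langle Q|\W_I$, written in a basis of the Fock space.

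By $\mathfrak W$-invariance we may take $H$ as in Lemma \ref{lem:vir}. For $Q\in H$, the image of $\cF_{Q'}$ is a submodule with no vector of energy $0$. So it is killed by every $\langle Q|\W_I$, and $B_d$ has corank at least $\p(d-d_H)$. Hence $l_H^{\,\p(d-d_H)}$ divides $\det B_d$. By Lemma \ref{lem:top}, these factors account for the whole degree of $\det K_d$.

It follows that $A_d$ is invertible at the generic point of $H$. There the homomorphism $M_Q\to\cF_Q$ is bijective, and we pull back the image of $|Q'\rangle$.
\end{proof}

\subsection{Residues}

We now use the first step of Jantzen's filtration \cite{Jan}. For the Virasoro algebra, the quantity $\nu$ below is the norm of a logarithmic primary, computed in \cite{Yan}. We only need to bound its zeros.

\begin{prop}\label{prop:res}
The poles of $N_d$ are at most simple and lie on the Kac hyperplanes with $d_H\le d$. For each $H$ there is a polynomial $c_H$ on $H$, independent of $d$, such that
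\[
\Res_HN_d=\frac{c_H(Q)}{D_H(Q)}\,N_{d-d_H}(Q').
\]
\end{prop}

\begin{proof}
\emph{Step 1: factorisation of the residue.} Choose a direction transverse to $H$, and write $K=K^0+l_HK^1+O(l_H^2)$ with $K^0$ and $K^1$ polynomial on $H$. At the generic point of $H$, Proposition \ref{prop:kac} shows that $K^0$ is invertible in energy less than $d_H$, and has corank one in energy $d_H$.

Let $u\in M_Q$ and $u'\in M_Q'$ span the two kernels in energy $d_H$, each normalised to have coprime polynomial coordinates. The vector $u$ is the highest-weight vector of Proposition \ref{prop:kac}. Since $\det K_{d_H}$ vanishes only to first order, $\nu=u'K^1u$ is a non-zero polynomial on $H$.

The two kernels of $K^0$ are submodules. So $u'$ is killed by the negative modes and is an eigenvector of the zero modes. Differentiating the invariance of $K$ shows that $K^1$ restricts to an invariant pairing between the kernels. As $\nu\neq0$, the vector $u'$ also has weight $Q'$. The homomorphisms $\phi$ and $\phi'$ given by (V1) therefore satisfy, in energy $d$,
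\[
\phi'K^1_d\,\phi=\nu\,K_{d-d_H}(Q').
\]

By (V2), both homomorphisms are injective at the generic point of $H$. They are also injective at the generic point of any irreducible divisor $X\subset H$, because $u$ and $u'$ do not vanish along $X$. Over the local ring of $H$ at any one of these points, complete their images to bases. In these bases
\[
K_d=\begin{pmatrix}l_H\,\nu K_{d-d_H}(Q')+O(l_H^2)&O(l_H)\\O(l_H)&B+O(l_H)\end{pmatrix},
\]
where $B$ has entries in the local ring. Hence, up to a unit of that ring,
\begin{equation}\label{eq:det}
\big(l_H^{-\p(d-d_H)}\det K_d\big)\big|_H=\nu^{\,\p(d-d_H)}\,\det K_{d-d_H}(Q')\,\det B .
\end{equation}
The left side is non-zero, so all the factors on the right are non-zero. Thus $K_d^{-1}$ has a simple pole along $H$, with residue $\nu^{-1}\phi\,K_{d-d_H}(Q')^{-1}\phi'$. Let $\ell'$ be the mirror image of $\ell$. By (V3),
\[
\Res_HN_d=\frac{\ell(u)\,\ell'(u')}\nu\,N_{d-d_H}(Q').
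\]
It remains to prove that $\nu$ divides $D_H$.

\emph{Step 2: the zeros of $\nu$.} Let $X\subset H$ be an irreducible divisor, and let $X'=X+m\eps_1\gamma^\vee$. Let $n(X)$ and $n(X')$ be the numbers of Kac hyperplanes containing $X$ and $X'$. They are finite, since each root contributes at most one. By the definition of $\Theta_H$,
\[
\operatorname{ord}_XD_H=n(X)-1-n(X').
\]
In \eqref{eq:det} we have $\operatorname{ord}_X\det B\ge0$. Proposition \ref{prop:kac} therefore gives, for every $d$,
\[
\sum_{H_1\supset X,\ H_1\ne H}\p(d-d_{H_1})\ \ge\ \p(d-d_H)\operatorname{ord}_X\nu+\sum_{H_2\supset X'}\p(d-d_H-d_{H_2}).
\]
Let $0<q<1$. Multiply by $q^d$, sum over $d$, and divide by the convergent series $\sum_d\p(d)q^d$. We obtain
\[
\sum_{H_1\supset X,\ H_1\ne H}q^{d_{H_1}}\ \ge\ q^{d_H}\operatorname{ord}_X\nu+\sum_{H_2\supset X'}q^{d_H+d_{H_2}} .
\]
Letting $q\to1$ gives $\operatorname{ord}_X\nu\le n(X)-1-n(X')=\operatorname{ord}_XD_H$.
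\end{proof}

\section{The Nekrasov instanton partition function}

\begin{thm}\label{thm:main}
For every simple group $G$ there is a constant $C\in\C^*$, independent of $Q,\eps_1,\eps_2$, such that $N_d=C^dZ_d$ for all $d\ge0$. After multiplying $\W^{i_+}$ and $\W^{i_-}$ by $\sqrt C$, we therefore have
\[
\langle w|w\rangle=\mathfrak Z .
\]
\end{thm}

We first record what this gives in combination with Section 3.

\begin{cor}\label{cor:main}
Let $G$ be any simple group, $\kappa\in\C^*$ and $Q$ regular, and normalise the generators as in Theorem \ref{thm:main}. The expansion of $\mathfrak Z$ in $\hbar^{1/2}$ is the Fock pairing of the partition functions of the two Airy structures of Theorem \ref{thm:airy}, with $\hbar^{h^\vee/2}T=\Lambda^{h^\vee}$. It is thus computed by the topological recursion \eqref{eq:TR}.
\end{cor}

\begin{proof}
Combine Corollary \ref{cor:norm} with Theorem \ref{thm:main}.
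\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both sides are rational in $(Q,\eps_1,\eps_2)$. So we may fix $\eps_1,\eps_2$ as in Section 5, provided that $C$ turns out not to depend on them.

Let $\tau(k)\le k$ be the number of divisors of $k$. Suppose that a rational function $\varphi$ on $\h$ has at most simple poles, all on Kac hyperplanes with $d_H=d$. Let $H=H_{\gamma,m,n}$ be one of these hyperplanes. Exactly $2\tau(mn)$ of them are parallel to $H$, counting $H$ itself. Hence
\begin{equation}\label{eq:degres}
\deg\Res_H\varphi\le\deg\varphi+2\tau(mn).
\end{equation}

\emph{Step 1: one instanton.} The hyperplanes with $d_H=1$ are the $H_{\gamma,1,1}$ with $\gamma$ long. By Lemma \ref{lem:top}, \eqref{eq:degres} and \eqref{eq:degD},
\[
\deg(c_H/D_H)=\deg\Res_HN_1\le4-2h^\vee=-\deg D_H .
\]
So $c_H$ is a constant. These hyperplanes form a single $\mathfrak W$-orbit, so the constant has the same value $C$ on all of them. Then $N_1-CZ_1$ has no poles and has negative degree, so it vanishes.

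Comparing leading terms in Lemmas \ref{lem:top} and \ref{lem:large} gives $f=-Cf_G$. Therefore $C\ne0$, and $C$ does not depend on $\eps_1,\eps_2$. We rescale $\W^{i_\pm}$ so that $C=1$.

\emph{Step 2: the difference.} Let $d\ge2$, and assume that $N_{d'}=Z_{d'}$ for all $d'<d$. Put $\varphi=N_d-Z_d$. If $d_H<d$, comparing the residues of $N_{d_H}$ and $Z_{d_H}$ gives $c_H=1$. By Theorem \ref{thm:geo} and Proposition \ref{prop:res}, $\varphi$ is then regular along $H$. So $\varphi$ has poles only on the hyperplanes with $d_H=d$, and on those
\[
\Res_H\varphi=\frac{c_H-1}{D_H}.
\]
The leading terms in Lemmas \ref{lem:top} and \ref{lem:large} cancel, so
\begin{equation}\label{eq:strict}
\deg\varphi<(2-2h^\vee)d .
\end{equation}
Combining \eqref{eq:degres}, \eqref{eq:strict} and \eqref{eq:degD}, we find
\begin{equation}\label{eq:key}
\deg(c_H-1)<2d+2\tau(mn)-4mn .
\end{equation}
By \eqref{eq:strict}, it suffices to show that $\varphi$ has no poles.

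\emph{Step 3: long roots.} If $\gamma$ is long, then $mn=d$, and the right side of \eqref{eq:key} is $2\tau(d)-2d\le0$. So $c_H=1$. This completes the induction in types ADE. In the other types, $\varphi$ now has poles only on hyperplanes attached to short roots, and we may assume that $r$ divides $d$.

\emph{Step 4: short roots, $r=3$.} The group $G_2$ has six short roots, so the denominator of $\varphi$ has degree at most $6\tau(d/3)\le2d$. By \eqref{eq:strict}, $\deg\varphi<-6d$. Hence $\varphi=0$.

\emph{Step 5: short roots, $r=2$.} Here $d=2mn$, and \eqref{eq:key} reads $\deg(c_H-1)<2\tau(mn)$. Choose a plane containing $\gamma$ that meets $\Phi$ in a system of type $B_2$. Its short roots are $\pm\gamma,\pm\beta$, and its long roots are $\pm\beta\pm\gamma$.

For $\alpha=\pm\beta+\gamma$, the terms of $\Theta_H$ indexed by $\alpha$ and $\alpha-2\gamma$ add up to
\[
\sum_{i=1}^{2m}\sum_{j=1}^{2n}\,[\alpha(Q)+i\eps_1+j\eps_2].
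\]
The terms indexed by $\pm\beta$ cancel. So $D_H$ has $8mn$ factors that are non-constant affine functions of $\beta(Q)$.

On the other hand, the poles of $\Res_H\varphi$ come from short roots only. The only short roots that restrict on $H$ to non-constant affine functions of $\beta(Q)$ are $\pm\beta$. So the denominator of $\Res_H\varphi$ has at most $2\tau(mn)$ factors of this kind.

It follows that $c_H-1$ is divisible by a polynomial of degree at least $8mn-2\tau(mn)$, which exceeds $2\tau(mn)$. Hence $c_H=1$. So $\varphi$ has no poles, and $N_d=Z_d$.
\end{proof}

\end{document}
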